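# The sharp modulus of continuity in the Krein–de Branges inverse spectral problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** By de Branges' theorem, the Weyl function of a canonical system determines its Hamiltonian. This contains the uniqueness theorems for Jacobi matrices, mass-spring chains and Krein strings. Continuity of the inverse map has been known only through compactness. We determine its modulus of continuity up to constant factors. It is $1/\log\log(1/\varepsilon)$ for arbitrary Hamiltonians and $(\log(1/\varepsilon))^{-1/4}$ for arbitrary strings. We also show that the first $N$ frequencies of a string or mass-spring chain, measured before and after a test mass is attached, determine its mass distribution to within $O(N^{-1/2})$, and that this rate is optimal. No regularity of the coefficients is assumed.

## 1. Introduction

Del Rio, Kudryavtsev and Silva [6] reconstruct the Jacobi matrix of a semi-infinite mass-spring system from its spectra before and after the first mass is changed. Their reconstruction uses infinitely many exact eigenvalues, whereas an experiment gives finitely many approximate ones. We ask how much such data determine. The natural setting for this question is the theory of canonical systems.

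### 1.1. Setting

A *Hamiltonian* is a measurable function $H$ on $[0,\infty)$ whose values are real symmetric $2\times2$ matrices with $H\ge0$ and $\operatorname{tr}H=1$. Define
$$
\partial_xT(x,z)=zJH(x)T(x,z),\quad T(0,z)=I,\quad J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\quad M(x)=\int_0^xH .
$$
Then $\det T=1$, $\|T(x,z)\|\le e^{x|z|}$ and $T(x,z)=I+zJM(x)+O(z^2)$. Matrix norms are operator norms.

The *Weyl function* $m$ on $\mathbb C_+$ is defined by requiring that $Y=T(\cdot,z)(m(z),1)^{\mathsf T}$ satisfy $\int_0^\infty Y^*HY<\infty$. The value $m\equiv\infty$ is allowed. The function $s=(m-i)/(m+i)$ is a Schur function: it is holomorphic and $|s|\le1$.

De Branges' theorem [4, 14] says that $H\mapsto s$ is a bijection onto the set of Schur functions. Krein strings correspond to diagonal $H$, or equivalently to $s(-\bar z)=\overline{s(z)}$. The bijection is a homeomorphism for the topologies given by
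$$
d_X(H_1,H_2)=\max_{0\le x\le X}\|M_1(x)-M_2(x)\|\quad(X>0),\qquad
\delta(H_1,H_2)=\max_{|z-i|\le1/2}|s_1(z)-s_2(z)| .
$$

### 1.2. Previous results

Qualitative continuity is classical; see Kasahara [12] for strings and [14, Ch. 5] in general. Its proof is a compactness argument and gives no rate. Bessonov and Gubkin [2, §2.1] note that explicit estimates for this homeomorphism are not known.

Explicit estimates exist for restricted classes:

- Sturm–Liouville operators in potential form: Marletta–Weikard [13] for finite data, and Savchuk–Shkalikov [15] and Hryniv [10] for uniform stability.
- Dirac operators with $L^2$ potentials [2].
- Finite-dimensional families near the free Hamiltonian [16].

These results do not cover general strings or general Hamiltonians.

### 1.3. Results

**Theorem 1.** *For $X>0$ and $0<\varepsilon\le1/100$,*
$$
\sup\{d_X(H_1,H_2):\ \delta(H_1,H_2)\le\varepsilon\}\asymp\frac1{\log\log(1/\varepsilon)},
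$$
$$
\sup\{d_X(H_1,H_2):\ \delta(H_1,H_2)\le\varepsilon,\ H_1,H_2\text{ diagonal}\}\asymp\frac1{(\log(1/\varepsilon))^{1/4}} .
$$
*The implied constants depend only on $X$.*

The constants in the upper bounds grow at most polynomially as $X\to\infty$. So the same rates hold for the metric $\sum_k2^{-k}d_k/(1+d_k)$ used in [2].

The second theorem concerns data in a bounded spectral window. Write $\mathbb D_R=\{|z|<R\}$, $\mathbb D_R^+=\mathbb D_R\cap\mathbb C_+$ and $\mathsf D=\operatorname{diag}(1,-1)$.

We say that $m_1,m_2$ *agree up to frequency $R$* if there is a holomorphic $\Theta:\mathbb D_R\to SL_2(\mathbb C)$, real on $(-R,R)$, such that
$$
\Theta(0)=I,\qquad\|\Theta-I\|\le\tfrac1{10},\qquad m_1=\frac{\Theta_{11}m_2+\Theta_{12}}{\Theta_{21}m_2+\Theta_{22}}\ \text{ on }\mathbb D_R^+ .
$$
The *symmetric case* is the one in which $H_1,H_2$ are diagonal and $\Theta(-z)=\mathsf D\Theta(z)\mathsf D$.

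This covers the two-spectra problem. Suppose that $m_1,m_2$ are real meromorphic functions with the same zeros and poles in $(-R,R)$, and that $\vartheta=m_1/m_2$ equals $1$ at $0$. Then $|\operatorname{Im}\log\vartheta|<\pi$ in $\mathbb D_R$. Hence $\Theta=\operatorname{diag}(\vartheta^{1/2},\vartheta^{-1/2})$ gives agreement up to frequency $cR$, with $c$ absolute.

**Theorem 2.** *If $m_1,m_2$ agree up to frequency $R$, then for every $X>0$*
$$
d_X(H_1,H_2)\le\frac{CX}{\log(2+RX)},\qquad\text{and}\qquad d_X(H_1,H_2)\le C\sqrt{X/R}\ \text{ in the symmetric case}.
$$
*Here $C$ is absolute. For $RX\ge1$, both bounds are attained up to an absolute factor.*

For the mechanical problem, a *string* is a measure $\mathfrak m$ on $[0,L)$. Its motion is governed by $-du'=z^2u\,d\mathfrak m$, with the end $0$ free and the end $L$ clamped [11]. We choose units so that $L\le1$ and the total mass is at most $1$. A finite or semi-infinite mass-spring chain with a free first mass is the case of point masses, the gaps being the reciprocal spring constants.

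Let $\mu(\xi)=\mathfrak m([0,\xi])$ for $0\le\xi<L$, with $\mu=0$ on $(-\infty,0)$ and $\mu=\infty$ on $[L,\infty)$. The Lévy distance between two strings is
$$
\mathcal L=\inf\{h>0:\ \mu_1(\xi-h)-h\le\mu_2(\xi)\le\mu_1(\xi+h)+h\ \text{ for all }\xi\}.
$$
Let $\omega_1<\omega_2<\cdots$ be the frequencies of the string. Let $\tilde\omega_1<\tilde\omega_2<\cdots$ be its frequencies after a known mass $\Delta>0$ is added at $0$. Finite lists are completed by $\infty$.

**Theorem 3.** *Suppose that for every $k\le N$ the frequencies $\omega_k$ of two strings agree within a factor $e^{\varepsilon}$, and so do their frequencies $\tilde\omega_k$, where $0\le\varepsilon\le1/2$. Then*
$$
\mathcal L\le C_\Delta\left(N^{-1/2}+(\log(1/\varepsilon))^{-1/2}\right).
$$
*The rate $N^{-1/2}$ is optimal, even if $\varepsilon=0$ and one of the strings is homogeneous.*

The constant does not depend on the number of masses or on their ratios. We do not claim that the exponent of the noise term in Theorem 3 is optimal.

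### 1.4. Method

We match points of the two systems by equating an energy at a large imaginary spectral parameter $ir$. We show that the quotient of the matched transfer matrices, in suitable moving frames, is bounded on $\mathbb D_r$. Cauchy's estimate and a differential inequality for a determinant then give an error $O(1/r)$.

The idea of playing two holomorphic functions against each other by Carleman's method comes from de Branges' proof of his ordering theorem [4]. We use Carleman's method in the form of Alt, Caffarelli and Friedman [1]. The frames are related to the Arov gauge [5] and to the hyperbolic paths of [17]. Sections 2–5 use neither de Branges spaces nor de Branges' theorem, so they also prove its uniqueness part.

Throughout, $y=\operatorname{Im}z$ and
$$p(z)=(1+|z|^2)/|y|.$$
Constants $c,C>0$ are absolute unless stated otherwise.

## 2. Two lemmas from function theory

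**Lemma 4.** *Let $S\ge32$. Let $u_1,u_2\ge0$ be locally Lipschitz and subharmonic near $\overline{\mathbb D}_S$. Suppose that both vanish on $\mathbb D_1$ and that $u_1u_2=0$ wherever $|y|\ge1$. Then*
$$
\sup_{\mathbb D_8}u_1\cdot\sup_{\mathbb D_8}u_2\le CS^{-2\nu}\sup_{\mathbb D_S}u_1\cdot\sup_{\mathbb D_S}u_2
$$
*with $\nu=1$. If $u_j(-z)=u_j(z)$ for both $j$, this holds with $\nu=2$.*

*Proof.* Put $I_j(\varrho)=\int_{\mathbb D_\varrho}|\nabla u_j|^2$. We may assume $I_j(16)>0$. For $\varrho\ge16$, let $\theta_j>0$ be the angular measure of $\{u_j>0\}$ on the circle $|z|=\varrho$. The two sets overlap in measure at most $2\pi/\varrho$.

Put $\alpha_j=0$ if $u_j>0$ on the whole circle, and $\alpha_j=\nu\pi/\theta_j$ otherwise. In the latter case each arc of positivity has length at most $\theta_j/\nu$. Wirtinger's inequality therefore gives $\int(\partial_\theta u_j)^2d\theta\ge\alpha_j^2\int u_j^2d\theta$. By subharmonicity, for almost every $\varrho$,
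$$
2\alpha_jI_j\le2\alpha_j\int u_j\,\varrho\,\partial_\varrho u_j\,d\theta\le\int\big((\varrho\,\partial_\varrho u_j)^2+(\partial_\theta u_j)^2\big)d\theta=\varrho I_j' .
$$
If both $\alpha_j$ are nonzero, then $\alpha_1+\alpha_2\ge4\nu\pi/(\theta_1+\theta_2)\ge2\nu(1-1/\varrho)$. If one vanishes, the other is at least $\nu\varrho/2\ge2\nu$. Integration gives
$$
I_1(S/2)I_2(S/2)\ge cS^{4\nu}I_1(16)I_2(16).
$$
Caccioppoli's inequality gives $I_j(S/2)\le C\sup_{\mathbb D_S}u_j^2$. Since $u_j=0$ on $\mathbb D_1$, the Poincaré and sub-mean value inequalities give $\sup_{\mathbb D_8}u_j^2\le CI_j(16)$. ∎

**Lemma 5.** *For each $C_0\ge1$ there are $c_*,\Lambda_0,C>0$ with the following property. Let $\Lambda\ge\Lambda_0$. Let $U_1,U_2\ge0$ be harmonic in $\mathbb C_+$ and continuous up to $\mathbb R$, with $U_1(i)=U_2(i)$. Put $h_1=-h_2=U_2-U_1$. Let $\Phi_1,\Phi_2$ be holomorphic $2\times2$ matrix functions on $\mathbb D_\Lambda$ with $\|\Phi_j(\bar z)\|=\|\Phi_j(z)\|$ and*
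$$
\big|\log^+\|\Phi_j\|-h_j^+\big|\le\log(C_0p)\quad\text{on }\mathbb D_\Lambda^+ .\tag{1}
$$
*Assume one of the following:*

- *(a) $U_1(i)\le c_*\log\Lambda$.*
- *(b) For both $j$, $U_j\le c_*\Lambda^2$ on $\mathbb D_\Lambda^+$ and $\Phi_j(-z)=-\mathsf D\Phi_j(z)\mathsf D$.*

*Then $\|\Phi_1\|,\|\Phi_2\|\le C$ on $\mathbb D_2$.*

*Proof.* Constants in this proof depend only on $C_0$. Let $v_j=\log^+\|\Phi_j\|$, which is subharmonic, and let $V_j(S)=\sup_{\mathbb D_S}v_j$. For $2\le S<\Lambda/2$, the mean of $\log p$ over $\mathbb D_{2S}$ is $O(\log S)$. Hence
$$
V_j(S)\le CS^{-2}\int_{\mathbb D_{2S}^+}h_j^++C\log S .\tag{2}
$$

**Step 1: separation.** Define
$$
\widehat\Phi_j(z)=\frac{\Phi_j(z)-\Phi_j(0)-z\Phi_j'(0)}{z^2},\qquad
u_j=\log^+\frac{\|\widehat\Phi_j\|}{(2C_0+3)e^{V_j(1)}} .
$$
By Cauchy's estimates and the maximum principle, $u_j=0$ on $\mathbb D_1$, and $\sup_{\mathbb D_S}u_j\le V_j(S)$ for $S\ge1$.

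At each point one of $h_1^+,h_2^+$ vanishes. If $|y|\ge1$, then (1) gives $\|\Phi_j\|\le2C_0|z|^2$ for that $j$, so $u_j=0$ there. Lemma 4 now gives
$$
\sup_{\mathbb D_8}u_1\cdot\sup_{\mathbb D_8}u_2\le CS^{-2\nu}V_1(S)V_2(S),\tag{3}
$$
with $\nu=1$ in case (a) and $\nu=2$ in case (b).

**Step 2: the right side of (3) is at most $1$ for some $S$.** We take $c_*$ small and then $\Lambda_0$ large. In case (b), the claim follows from (2) with $S=\Lambda/3$.

In case (a), the Poisson representations of $U_1,U_2$ give
$$
h_1(z)=\beta y+\int\frac{y\,d\sigma(\xi)}{|\xi-z|^2},\qquad|\beta|+\int\frac{d|\sigma|(\xi)}{1+\xi^2}\le2c_*\log\Lambda .
$$
Put $b(S)=\int S(S+|\xi|)^{-3}d|\sigma|(\xi)$. By Fubini's theorem, $\int_1^\infty b(S)\,dS/S\le c_*\log\Lambda$. So there is $S\in[\sqrt\Lambda,\Lambda/10]$ with $b(S)\le\eta:=3c_*$. We may assume $\log S\le\eta S$.

Let $a=\beta+\int_{|\xi|>16S}\xi^{-2}d\sigma$, so that $|a|\le C\log\Lambda$. Interchanging the indices if necessary, assume $a\ge0$. On $\mathbb D_{8S}^+$,
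$$
|h_1-ay|\le C\eta y+\int_{|\xi|\le16S}\frac{y\,d|\sigma|(\xi)}{|\xi-z|^2},\qquad|\sigma|([-16S,16S])\le C\eta S^2 .
$$
Thus $|h_1-ay|\le C\eta S^2/y$ pointwise, and the mean of $|h_1-ay|$ over $\mathbb D_{8S}^+$ is at most $C\eta S$. By (2),
$$
V_1(4S)\le C(a+\eta)S,\qquad V_2(4S)\le C\eta S .
$$
If $a\le\eta$, the right side of (3) is at most $C\eta^2\le1$.

If $a>\eta$, the pointwise bound shows that $h_2^+=0$ in $\mathbb D_{8S}^+$ wherever $y>CS\sqrt{\eta/a}$. By (1) and the sub-mean value inequality,
$$
V_2(kS)\le C\sqrt{\eta/a}\;V_2(2kS)+C\log S\qquad(k=1,2).
$$
Hence $V_2(S)\le C\eta^2S/a+C\log S$. The right side of (3) is then at most $C\eta^2+C\Lambda^{-1/2}\log^2\Lambda\le1$.

**Step 3: one function is bounded.** After relabelling, we may assume $u_1\le1$ on $\mathbb D_8$. With $A=V_1(1)$, this gives $V_1(8)\le A+C$.

By (1), $h_1\le A+C$ on $|z-i|\le1/2$. Since $h_1(i)=0$, Harnack's inequality gives $h_1\le\frac23A+C$ on $|z-i|\le1/4$. By (1), $v_1\le\frac23A+C$ on this small disc.

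Choose $z_0\in\overline{\mathbb D}_1$ with $v_1(z_0)=A$. The disc of radius $3$ about $z_0$ contains the small disc and lies in $\mathbb D_8$. Averaging over it gives $A\le A+C-A/432$. Thus $A\le C$, and $V_1(8)\le C$.

**Step 4: so is the other.** Let $w$ map $\mathbb D_8^+$ conformally onto $\mathbb D_1$, with $w(i)=0$. Then $|w'|$ is bounded above on $\mathbb D_8^+$ and bounded below on $\mathbb D_4^+$. The area mean value property gives $\int_{\mathbb D_8^+}h_1|w'|^2=\pi h_1(i)=0$. Therefore
$$
\int_{\mathbb D_4^+}h_2^+\le C\int_{\mathbb D_8^+}h_2^+|w'|^2=C\int_{\mathbb D_8^+}h_1^+|w'|^2\le C,
$$
by (1) and Step 3. Now (2) gives $V_2(2)\le C$. ∎

## 3. Moving frames

Let $\mathbf e=(1,i)^{\mathsf T}/\sqrt2$ and $q(u)=iu^*Ju$. Then
$$
q(\alpha\mathbf e+\beta\bar{\mathbf e})=|\alpha|^2-|\beta|^2,
$$
and $q$ is invariant under $SL_2(\mathbb R)$. Along a solution of $Y'=zJHY$ we have $q(Y)'=2y\,Y^*HY$.

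The vector $(m,1)^{\mathsf T}$ is proportional to $\bar{\mathbf e}+s\mathbf e$. The standard fact that $m$ lies in every Weyl disc reads
$$
q\big(T(x,z)(\bar{\mathbf e}+s(z)\mathbf e)\big)\le0\qquad(x\ge0,\ z\in\mathbb C_+).\tag{4}
$$

Fix $r>0$. Put $u(x)=T(x,ir)\mathbf e$ and $t(x)=\log q(u(x))$, so that $0\le t(x)\le2rx$. Since $q(u)=2\det(\operatorname{Re}u,\operatorname{Im}u)$, there is a unique $F(x)\in SL_2(\mathbb R)$ with
$$
Fu=e^{t/2}\mathbf e .
$$
Put $P=F^{\mathsf T}F$. Then $P>0$, $\det P=1$ and $P(0)=I$.

**Lemma 6.** *The function $t(x)$ is increasing and locally bi-Lipschitz. Regarding $M$ and $P$ as functions of $t$, we have*
$$
2rM=P-I+\int_0^tP,\qquad P\le I+\int_0^tP .\tag{5}
$$

*Proof.* We have $uu^*=\frac12e^t(P^{-1}+iJ)$. Hence $t'=r\operatorname{tr}(HP^{-1})$, which is locally bounded above and away from zero.

Take real parts in $(uu^*)'=ir(JHuu^*+uu^*HJ)$. This gives $(e^tP^{-1})'=2re^tJ^{\mathsf T}HJ$. Since $P=JP^{-1}J^{\mathsf T}$, we obtain $P'+t'P=2rH$, which integrates to the first formula.

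Finally, $H\le\operatorname{tr}(HP^{-1})P$. So $dP/dt\le P$, which gives the second formula. ∎

## 4. Comparison of transfer matrices

We treat two hypotheses together.

- **(A)** $m_1,m_2$ agree up to frequency $R$.
- **(B$_n$)** On $\mathbb C_+$,
$$
|s_1(z)-s_2(z)|\le4\exp\big(-\min\{ny/|z+i|^2,\ \sqrt n\}\big).
$$

Under (B$_n$) we put $R=\sqrt n/100$ and $\Theta=I$. The symmetric case then means that $H_1,H_2$ are diagonal.

Let $R$ be large, let $c_1$ be a small absolute constant, and put
$$
r=\begin{cases}c_1\log R&\text{in general},\\ c_1\sqrt R&\text{in the symmetric case},\end{cases}\qquad\Lambda=\frac R{2r}.
$$
In particular $1\le r\le\sqrt R$.

Apply Section 3 to both systems. Let $x_j(t)$ be the inverse of $t_j(x)$, and let $t_*=\min\{t_1(1),t_2(1)\}$. For $0\le t\le t_*$, we evaluate $F_j,P_j,M_j$ at $x_j=x_j(t)\le1$. Define, for $z\in\mathbb D_{2\Lambda}$,
$$
\mathcal T_1(z)=F_1T_1(x_1,rz)\Theta(rz),\qquad\mathcal T_2(z)=F_2T_2(x_2,rz),\qquad W=\mathcal T_1\mathcal T_2^{-1}.
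$$

**Proposition 7.** *For every $t\in[0,t_*]$, we have $\|W\|\le C$ on $\mathbb D_1$.*

*Proof.* By (5), $\|F_j\|^2\le2+2r$. Hence
$$
\|F_jT_j(x_j,rz)\|\le e^{r(1+|z|)}.\tag{6}
$$

**Step 1: the growing solutions.** Let $y\ge0$ and $V=F_jT_j(x_j,rz)$. Write
$$
V\mathbf e=a_j\mathbf e+b_j\bar{\mathbf e},\qquad V\bar{\mathbf e}=\hat a_j\mathbf e+\hat b_j\bar{\mathbf e}.
$$
Since $q(Vu)\ge q(u)$,
$$
|a_j+w\hat a_j|^2\ge|b_j+w\hat b_j|^2+1-|w|^2 .\tag{7}
$$
Thus $|a_j|\ge1$ and $|\hat a_j|\le|a_j|$. The functions $U_j=\log|a_j|$ are nonnegative, harmonic in $\mathbb C_+$ and continuous up to $\mathbb R$. By the choice of frames,
$$
b_j(i)=0,\qquad U_1(i)=U_2(i)=t/2\le r .
$$

Put $\varphi_j=\mathcal T_j\mathbf e$. We have $\Theta\mathbf e=\alpha(\mathbf e+w\bar{\mathbf e})$ with $|\alpha-1|\le1/10$ and $|w|\le1/9$. So (7) shows that on $\mathbb D_{2\Lambda}^+$,
$$
\varphi_j=\alpha_j(\mathbf e+\sigma_j^-\bar{\mathbf e}),\qquad|\sigma_j^-|<1,\qquad|\varphi_j|\asymp e^{U_j}.
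$$
At $z=i$, the map $w\mapsto(b_j+w\hat b_j)/(a_j+w\hat a_j)$ sends the unit disc into itself and fixes $0$. Schwarz's lemma gives $|\sigma_j^-(i)|\le1/9$.

**Step 2: the Weyl solutions.** Under (B$_n$), put $f_j(z)=\bar{\mathbf e}+s_j(rz)\mathbf e$. Under (A), put $f_1=f_2=\bar{\mathbf e}+s_2(rz)\mathbf e$. Then $\Theta(rz)f_1$ is proportional to $\bar{\mathbf e}+s_1(rz)\mathbf e$ in both cases. By (4),
$$
\psi_j:=\mathcal T_jf_j=\beta_j(\bar{\mathbf e}+\sigma_j^+\mathbf e),\qquad|\sigma_j^+|\le1 .
$$
Since $\det\mathcal T_j=1$, we have $\alpha_j\beta_j(1-\sigma_j^+\sigma_j^-)=1$. It follows that
$$
g_j:=\varphi_j^{\mathsf T}\psi_j=\frac{1+\sigma_j^+\sigma_j^-}{1-\sigma_j^+\sigma_j^-}
$$
has positive real part in $\mathbb D_{2\Lambda}^+$, that $|g_j(i)|\le2$, and that $1\le|\varphi_j||\psi_j|\le|1+g_j|$.

The map $z\mapsto z/(1+z^2/(4\Lambda^2))$ takes $\mathbb D_{2\Lambda}^+$ conformally onto $\mathbb C_+$. On $|z|\le\Lambda$ it changes moduli, imaginary parts and lengths by bounded factors. The Herglotz representation therefore gives
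$$
1\le|\varphi_j||\psi_j|\le Cp\ \text{ on }\mathbb D_\Lambda^+,\qquad\int_{-\Lambda}^\Lambda\frac{\operatorname{Re}g_j(\xi)}{1+\xi^2}\,d\xi\le C .\tag{8}
$$

Define the mixed Green matrices
$$G_1=\psi_1\varphi_2^{\mathsf T},\qquad G_2=\psi_2\varphi_1^{\mathsf T}.$$
They are bounded holomorphic functions on $\mathbb D_{2\Lambda}^+$. With $h_1=-h_2=U_2-U_1$, (8) gives
$$
ce^{h_j}\le\|G_j\|\le Cp\,e^{h_j}\quad\text{on }\mathbb D_\Lambda^+.\tag{9}
$$

**Step 3: boundary values.** With real parts taken entrywise, we claim that
$$
\int_{-\Lambda}^\Lambda\frac{\|\operatorname{Re}G_j(\xi)\|}{1+\xi^2}\,d\xi\le C .\tag{10}
$$
For $|s|\le1$,
$$
\operatorname{Re}\big((\bar{\mathbf e}+s\mathbf e)\mathbf e^{\mathsf T}\big)=\frac12\begin{pmatrix}1+\operatorname{Re}s&-\operatorname{Im}s\\-\operatorname{Im}s&1-\operatorname{Re}s\end{pmatrix}\ge0 .
$$
So $\Sigma_j:=\operatorname{Re}(f_j\mathbf e^{\mathsf T})\ge0$. Let $k=3-j$. The matrices $\mathcal T_j$ are real on the real axis, so almost everywhere on it
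$$
\operatorname{Re}G_j=\mathcal T_j\Sigma_j\mathcal T_k^{\mathsf T},\qquad\operatorname{Re}g_j=\operatorname{tr}(\mathcal T_j\Sigma_j\mathcal T_j^{\mathsf T}).
$$
By the Cauchy–Schwarz inequality,
$$
2\|\operatorname{Re}G_j\|\le\operatorname{Re}g_j+\operatorname{tr}(\mathcal T_k\Sigma_j\mathcal T_k^{\mathsf T}).
$$
Under (A) we have $\Sigma_1=\Sigma_2$, and (10) follows from (8).

Under (B$_n$), the following holds almost everywhere on $\mathbb R$:
$$
0\le\operatorname{tr}(\mathcal T_k\Sigma_j\mathcal T_k^{\mathsf T})=\operatorname{Re}g_k+\operatorname{Re}\big((s_j-s_k)(r\xi)\,\varphi_k^{\mathsf T}\varphi_k\big).\tag{11}
$$
In this case $g_k$ has positive real part in all of $\mathbb C_+$, so $\int_{\mathbb R}\operatorname{Re}g_k\,(1+\xi^2)^{-1}d\xi\le C$. Introduce the entire cutoff
$$
\chi(\zeta)=\frac1{\sqrt{\pi R}}\int_{-2R}^{2R}e^{-(\zeta-\tau)^2/R}\,d\tau .
$$
It satisfies $0\le\chi\le1$ on $\mathbb R$, $\chi\ge1/2$ on $[-R/2,R/2]$, and
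$$
|\chi(\xi+iy)|\le\exp\big(y^2/R-(|\xi|-2R)_+^2/R\big).
$$
Multiply (11) by $\chi(r\xi)/(1+\xi^2)$ and integrate. It remains to bound
$$
\int_{\mathbb R}(s_j-s_k)(\zeta)\,\Psi(\zeta)\chi(\zeta)\,\frac{r\,d\zeta}{r^2+\zeta^2},\qquad\Psi(\zeta)=(\varphi_k^{\mathsf T}\varphi_k)(\zeta/r).
$$
The function $\Psi$ is entire, and $|\Psi(\zeta)|\le e^{2r+2|\zeta|}$ by (6). Also $\Psi(ir)=e^t\mathbf e^{\mathsf T}\mathbf e=0$. So we may move the contour to $\zeta=\xi+iR$ without a residue.

On that line $r/|r^2+\zeta^2|\le1$. For $|\xi|\ge10R$ we have $|\Psi\chi|\le e^{-3|\xi|}$. For $|\xi|\le10R$ we have $|\Psi\chi|\le e^{25R}$, while (B$_n$) gives $|s_1-s_2|\le4e^{-96R}$. The integral is therefore bounded, and (10) follows.

**Step 4: continuation across the real axis.** Put
$$
\Phi_j(z)=G_j(z)-\frac1{\pi i}\int_{-\Lambda}^\Lambda\Big(\frac1{\xi-z}-\frac\xi{1+\xi^2}\Big)\operatorname{Re}G_j(\xi)\,d\xi .
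$$
By (10), $\|\Phi_j-G_j\|\le Cp$. Together with (9), this gives (1) with an absolute $C_0$.

The harmonic function $\operatorname{Re}\Phi_j$ is bounded and has boundary values zero almost everywhere on $(-\Lambda,\Lambda)$. So $\Phi_j$ extends holomorphically to $\mathbb D_\Lambda$ by $\Phi_j(\bar z)=-\overline{\Phi_j(z)}$.

In the general case, $U_1(i)\le c_1\log R$. Thus condition (a) of Lemma 5 holds if $c_1$ is small.

In the symmetric case, $T_j(x,-z)=\mathsf DT_j(x,z)\mathsf D$ and $\mathsf D\mathbf e=\bar{\mathbf e}$. Hence $T_j(x,ir)\mathbf e$ has a real first entry and an imaginary second entry, and $F_j$ is diagonal. It follows that $G_j(-\bar z)=\mathsf D\overline{G_j(z)}\mathsf D$. The function $\Phi_j$ inherits this identity, so $\Phi_j(-z)=-\mathsf D\Phi_j(z)\mathsf D$. By (6), $U_j\le2r\Lambda=R=4c_1^2\Lambda^2$ on $\mathbb D_\Lambda^+$. Thus condition (b) holds if $c_1$ is small.

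In both cases Lemma 5 gives $\|G_j\|\le Cp$ on $\mathbb D_2^+$.

**Step 5: the bound for $W$.** We have $\bar{\mathbf e}\mathbf e^{\mathsf T}-\mathbf e\bar{\mathbf e}^{\mathsf T}=-iJ$ and $J\mathcal T_2^{\mathsf T}=\mathcal T_2^{-1}J$. Therefore
$$
G_1-G_2^{\mathsf T}=-iWJ+\mathcal E .
$$
Here $\mathcal E=0$ under (A), and $\mathcal E=(s_1-s_2)(rz)\,\varphi_1\varphi_2^{\mathsf T}$ under (B$_n$).

In the second case, (6) gives $\|\mathcal E\|\le2e^{6r}$ on $\mathbb D_2^+$. By (B$_n$), $\|\mathcal E\|\le4$ there unless $y\le54r^2/n$. Since $r\le n^{1/4}$,
$$
\int_{\mathbb D_2^+}\log^+\|\mathcal E\|\le C+Cr^3/n\le C .
$$
As $W(\bar z)=\overline{W(z)}$, we obtain $\int_{\mathbb D_2}\log^+\|W\|\le C$ in both cases. The sub-mean value inequality finishes the proof. ∎

## 5. The upper bounds in Theorems 1 and 2

**Proposition 8.** *There are absolute constants $c_0,C>0$ such that (A) or (B$_n$) implies $d_{c_0}(H_1,H_2)\le C/\log(2+R)$. In the symmetric case, $d_{c_0}(H_1,H_2)\le CR^{-1/2}$.*

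*Proof.* Since $d_X\le X$, we may assume that $R$ is large. We must show that $d_{c_0}\le C/r$.

Write $\Theta'(0)=JK$. Then $K$ is real symmetric and $\|K\|\le1/(10R)$. We have
$$
W(0)=F_1F_2^{-1},\qquad W(0)^{-1}W'(0)=rJF_2^{-\mathsf T}(M_1+K-M_2)F_2^{-1}.
$$
Since $\det W=1$, Proposition 7 and Cauchy's estimate give, on $[0,t_*]$,
$$
cP_2\le P_1\le CP_2,\qquad-\frac CrP_2\le M_1+K-M_2\le\frac CrP_2 .\tag{12}
$$
The matrix $P_2$ may have norm of order $r$, so a further argument is needed. Put
$$
\Gamma(t)=\frac1{2r}\Big(\int_0^tP_2-I\Big),\qquad N_1=M_1+K,\qquad N_2=M_2 .
$$
Both $N_j$ are nondecreasing in $t$. By (5) and (12),
$$
-\eta P_2\le N_j-\Gamma\le\eta P_2\quad\text{on }[0,t_*],\qquad\eta=C/r .\tag{13}
$$

We claim that
$$
\det\big(N_j(t)-\Gamma(\tau)\big)\ge-\eta^2\qquad\text{for all }t,\tau\in[0,t_*].\tag{14}
$$
Fix $t$ and put $Z(\tau)=N_j(t)-\Gamma(\tau)$. Let $\lambda_-\le\lambda_+$ be the eigenvalues of $P_2(\tau)^{-1}Z(\tau)$. Since $\det P_2=1$,
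$$
\det Z=\lambda_-\lambda_+,\qquad\frac d{d\tau}\det Z=-\frac{\lambda_-+\lambda_+}{2r}.
$$
At $\tau=t$, (14) follows from (13).

For $\tau\ge t$ we have $Z(\tau)\le N_j(\tau)-\Gamma(\tau)$, so $\lambda_+\le\eta$. If $\det Z<-\eta^2$, then $\lambda_-<-\eta$, and the derivative of $\det Z$ is positive. Hence $\det Z$ cannot fall below $-\eta^2$ as $\tau$ increases.

For $\tau\le t$ we have $\lambda_-\ge-\eta$. If $\det Z<-\eta^2$, then $\lambda_+>\eta$, and the derivative is negative. Hence $\det Z$ cannot fall below $-\eta^2$ as $\tau$ decreases. This proves (14).

By (5), $2rx_j+2=\operatorname{tr}P_j+\int_0^t\operatorname{tr}P_j$. By (12), these quantities are comparable for $j=1,2$. One of $x_1(t_*),x_2(t_*)$ equals $1$, so both are at least an absolute $c$ when $r$ is large. The second part of (5) gives $\operatorname{tr}\Gamma\ge x_2/2-1/r$. Thus $x_1(t_*)$, $x_2(t_*)$ and $\operatorname{tr}\Gamma(t_*)$ all exceed an absolute $c_0>0$. Also $\operatorname{tr}\Gamma(0)<0$.

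Given $x\in[0,c_0]$, choose $\tau\le t_*$ with $\operatorname{tr}\Gamma(\tau)=x$. Returning to the variable $x$ in $M_j$, put
$$
Z_1=M_1(x)+K-\Gamma(\tau),\qquad Z_2=M_2(x)-\Gamma(\tau).
$$
Then $|\operatorname{tr}Z_j|\le1/R$, and $\det Z_j\ge-\eta^2$ by (14). Since $Z_j$ is symmetric,
$$
\|Z_j\|^2\le(\operatorname{tr}Z_j)^2-2\det Z_j\le C/r^2 .
$$
Hence $\|M_1(x)-M_2(x)\|\le C/r$. ∎

**Scaling.** The Hamiltonian $H^a(x)=H(ax)$ has Schur function $s(z/a)$, and
$$d_X(H_1,H_2)=a\,d_{X/a}(H_1^a,H_2^a).$$
This scaling replaces $R$ by $aR$ in (A). It turns (B$_n$) into (B$_{n'}$) with $n'=n\min(a,1/a)$.

Taking $a=X/c_0$ proves the upper bounds in Theorem 2. It also gives
$$
(\mathrm B_n)\ \Longrightarrow\ d_X\le\frac{C_X}{\log(2+n)},\quad\text{and}\quad d_X\le C_Xn^{-1/4}\ \text{ for diagonal }H_1,H_2,\tag{15}
$$
with $C_X=O(X^2)$ for $X\ge1$.

Now suppose $\delta(H_1,H_2)\le\varepsilon=e^{-n}$, and put $w=(z-i)/(z+i)$. The disc $|w|\le1/5$ lies in $|z-i|\le1/2$. Also $\log(1/|w|)\ge(1-|w|^2)/2=2y/|z+i|^2$. The three circles theorem gives
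$$
|s_1(z)-s_2(z)|\le2\exp(-ny/|z+i|^2)\qquad(z\in\mathbb C_+).\tag{16}
$$
So (B$_n$) holds, and (15) proves the upper bounds in Theorem 1.

## 6. The upper bound in Theorem 3

Complete the graph of the mass function by vertical segments at its jumps. Starting from the origin, parametrize it as $(\xi(x),\mu(x))$ with $x=\xi+\mu$. The Hamiltonian of the string is $H=\operatorname{diag}(\mu',\xi')$. It equals $\operatorname{diag}(1,0)$ beyond $\ell=L+\mathfrak m([0,L))\le2$.

The Lévy distance is the largest displacement between the graphs along the lines $\xi+\mu=\text{const}$. Thus
$$\mathcal L=\sup_x|\xi_1(x)-\xi_2(x)|=d_2(H_1,H_2).$$

Write the first row of $T(\ell,z)$ as $(A,-B)$, so that $m=B/A$. The zeros of $A$ are $\pm\omega_k$, and those of $\widetilde A=A-\Delta zB$ are $\pm\tilde\omega_k$. Since $m-1/(\Delta z)$ is a Herglotz function, $0<\tilde\omega_1<\omega_1<\tilde\omega_2<\cdots$. Hadamard's theorem gives the product formula (compare [6, §4])
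$$
\Pi(z):=1-\Delta zm(z)=\prod_k\frac{1-z^2/\tilde\omega_k^2}{1-z^2/\omega_k^2}=\exp\Big(-\int_0^\infty\frac{2z^2}{\tau^2-z^2}\,\kappa(\tau)\frac{d\tau}\tau\Big),\tag{17}
$$
where $\kappa$ is the indicator of $\bigcup_k(\tilde\omega_k,\omega_k)$. Since $|A(z)|\le e^{2|z|}$, Jensen's formula gives $\omega_N\ge N/3$.

Conversely, let $0\le\kappa\le1$ be any measurable function vanishing near $0$, and define $\Pi$ by the exponential in (17). As a function of $z^2$, $1-\Pi$ is Herglotz, is holomorphic off a half-line in $(0,\infty)$, and vanishes at $0$. Hence
$$
\frac{1-\Pi(z)}{\Delta z}=\beta z+\int_0^\infty\frac{z\,d\sigma(\lambda)}{\lambda-z^2}\qquad(\beta\ge0,\ \sigma\ge0).
$$
This is an odd Herglotz function, so it is the Weyl function of a diagonal Hamiltonian.

Now take two strings as in Theorem 3. After decreasing $N$, it suffices to prove $\mathcal L\le C_\Delta N^{-1/2}$ when $\varepsilon\le e^{-2N}$ and $N$ is large in terms of $\Delta$. Let $\kappa_3=\kappa_2$ on $(0,N/3)$ and $\kappa_3=\kappa_1$ elsewhere. This defines $\Pi_3$, $m_3$ and a diagonal $H_3$.

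*Comparison of $H_3$ with $H_2$.* The quotient $\vartheta=\Pi_3/\Pi_2$ is even and holomorphic on $\mathbb D_{N/6}$, where $|\log\vartheta|\le C|z|^2/N^2$. Moreover $m_3=\vartheta m_2+(1-\vartheta)/(\Delta z)$. So
$$
\Theta=\vartheta^{-1/2}\begin{pmatrix}\vartheta&(1-\vartheta)/(\Delta z)\\0&1\end{pmatrix}\tag{18}
$$
gives symmetric agreement up to frequency $cN$. By Theorem 2, $d_2(H_3,H_2)\le CN^{-1/2}$.

*Comparison of $H_3$ with $H_1$.* We verify (B$_n$) with $n=N^2$. It is trivial where $ny/|z+i|^2\le1/2$. At all other points $|z|/y\le n$ and $|z|\ge1/(2n)$.

We have $\int|\kappa_1-\kappa_3|\,d\tau/\tau\le2N\varepsilon$ and $|\tau^2-z^2|\ge|z|y$. So $|\log(\Pi_3/\Pi_1)|\le4Nn\varepsilon$ at these points, and
$$
|s_1-s_3|\le\frac{2\,|m_1-1/(\Delta z)|}{|m_1+i|}\,\Big|1-\frac{\Pi_3}{\Pi_1}\Big|\le C_\Delta Nn^2\varepsilon\le e^{-N}.
$$
By (15), $d_2(H_1,H_3)\le CN^{-1/2}$. The triangle inequality completes the proof. ∎

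## 7. Sharpness

We use the classical fact that a real rational Weyl function corresponds to a Hamiltonian made of finitely many intervals, on each of which $H$ is a constant rank-one projection [14, Ch. 5]. The last interval is a half-line. These are the systems associated with finite Jacobi matrices.

**Lemma 9.** *Let $m(z)=\sum_\lambda\rho_\lambda\big(\frac1{\lambda-z}-\frac1\lambda\big)$ be a finite nonempty sum, with $\lambda\in\mathbb R\setminus\{0\}$ and $\rho_\lambda>0$. Put $A=\prod_\lambda(1-z/\lambda)$ and $B=mA$. Then there is $\ell$ such that $H=\operatorname{diag}(1,0)$ on $(\ell,\infty)$, and $T(\ell,z)$ is a polynomial of degree $\deg A$ with first row $(A,-B)$. The entries of $M(\ell)$ are*
$$
M_{11}=\sum_\lambda\frac1{\rho_\lambda\lambda^2A'(\lambda)^2},\qquad M_{12}=\sum_\lambda\frac1\lambda,\qquad M_{22}=\sum_\lambda\frac{\rho_\lambda}{\lambda^2}.
$$

*Proof.* Let $H=vv^{\mathsf T}$ on the maximal final half-line $(\ell,\infty)$. Square integrability forces $v^{\mathsf T}T(\ell,z)(m,1)^{\mathsf T}=0$. Since $m(0)=0$, we get $v=\pm(1,0)^{\mathsf T}$. As $\det T=1$, the entries of the first row are coprime, so that row is $(A,-B)$.

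Let $v_1,\dots,v_k$ be the directions on the preceding maximal intervals. Then $T(\ell,z)$ is a product of factors $I+zl_jJv_jv_j^{\mathsf T}$. Its leading coefficient is a nonzero multiple of $Jv_kv_1^{\mathsf T}$. This matrix has a nonzero first row, because $v_k$ is not parallel to $v$. So $\deg T=\deg A$.

The identity $\partial_zT(\ell,0)=JM(\ell)$ gives $M_{12}=-A'(0)$, $M_{22}=m'(0)$ and $M_{11}=(T_{21}/A)'(0)$. The function $T_{21}/A$ is bounded at infinity. Its residue at $\lambda$ is $1/(A'(\lambda)B(\lambda))=-1/(\rho_\lambda A'(\lambda)^2)$. This gives the formula for $M_{11}$. ∎

### 7.1. General Hamiltonians

Let $N$ be large and $\gamma=1/\log N$. For $k\le N$ put $\lambda_k=(k-\frac12)^{1+\gamma}$, so that $k/4\le\lambda_k\le ek$. Let
$$
A_1(z)=\prod_{k\le N}(1-z^2/\lambda_k^2).
$$
For $u>0$ we have $|1-u^{1+\gamma}|\ge\max(1,u)^\gamma|1-u|$. Apply this with $u_j=(k-\frac12)^2/(j-\frac12)^2$. The product formula for the cosine gives $\prod_{j\le N,\,j\ne k}|1-u_j|\ge\frac\pi2(k-\frac12)$. Also $\sum_{j<k}\log u_j\ge k-1$. Hence
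$$
|\lambda_kA_1'(\pm\lambda_k)|\ge ck\,e^{\gamma k}.
$$

Let $\mathcal Z$ consist of the $\lfloor\gamma N/20\rfloor$ largest positive zeros of $A_1$. They all exceed $N/2$, and
$$
\theta:=\sum_{\lambda\in\mathcal Z}\frac1\lambda\quad\text{satisfies}\quad c\gamma\le\theta\le\gamma/10 .
$$
Put $A_2=A_1/\prod_{\lambda\in\mathcal Z}(1-z/\lambda)$. The divisor has modulus at most $e^{\theta|z|}$. So at the remaining zeros $\lambda=\pm\lambda_k$ we have $|\lambda A_2'(\lambda)|\ge ck\,e^{\gamma k/2}$.

Define $m_j$ as in Lemma 9, summing over the zeros of $A_j$ with weights $\rho_{\pm\lambda_k}=e^{-\gamma k}$. For both systems,
$$\ell=M_{11}+M_{22}\le C\sum_kk^{-2}\le X_0,$$
with $X_0$ absolute. The off-diagonal entries of $M_1(X_0)$ and $M_2(X_0)$ are $0$ and $-\theta$. Therefore
$$
d_{X_0}(H_1,H_2)\ge c/\log N .
$$

On the other hand, $m_1-m_2$ involves only the poles in $\mathcal Z$. So $|m_1-m_2|\le e^{-\gamma N/2}$ on $\mathbb D_{N/4}$. The matrix $\Theta=\left(\begin{smallmatrix}1&m_1-m_2\\0&1\end{smallmatrix}\right)$ gives agreement up to frequency $N/4$, and
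$$
\delta(H_1,H_2)\le2\exp\big(-N/(2\log N)\big).
$$
This proves the general lower bounds in Theorems 1 and 2 for $X=X_0$. Scaling gives every other $X$, since by (16) it changes the exponent in the bound for $\delta$ by a factor depending only on $X$.

### 7.2. Strings with finitely many known frequencies

The approximating strings in this subsection and the next are related to the optimal finite-difference grids of [3, 7].

The homogeneous string of length and mass $1$ has $H=I/2$ on $[0,2]$, $m=\tan z$ and $\omega_k=\pi(k-\frac12)$. Keep only the factors with $k\le N$ in (17). By Section 6 and Lemma 9, this gives a finite chain with exactly the same first $N$ frequencies in both spectra. Its length $L_N=m_N'(0)$ satisfies
$$
0\le1-L_N\le\Delta^{-1}\int_{\omega_N}^\infty2\tau^{-3}d\tau=\frac1{\Delta\omega_N^2}.
$$

Its total mass $\mu_N$ is the entry $M_{11}$ of Lemma 9. The term corresponding to a pole $\lambda$ equals $\Delta/|\lambda A'(\lambda)\widetilde A(\lambda)|$. For the untruncated functions $A=\cos z$ and $\widetilde A=\cos z-\Delta z\sin z$, this expression is $\lambda^{-2}$. Hence
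$$
\mu_N=\sum_{k\le N}\frac2{\omega_k^2}\prod_{j>N}\Big(1-\frac{\omega_k^2}{\omega_j^2}\Big)\Big(1-\frac{\omega_k^2}{\tilde\omega_j^2}\Big)\le\sum_{k\ge1}\frac2{\omega_k^2}e^{-c\omega_k^2/N}\le1-\frac c{\sqrt N}.
$$
The last step uses $\sum_k2\omega_k^{-2}=1$ and the terms with $k\ge\sqrt N$.

Evaluating at $x=L_N+\mu_N\le2$ gives
$$\mathcal L\ge(L_N-\mu_N)/2\ge cN^{-1/2}$$
for large $N$. This completes the proof of Theorem 3.

Take $\Delta=1$. By (18), the two strings agree symmetrically up to frequency $cN$. After scaling, this also completes the proof of Theorem 2.

### 7.3. Strings with close Weyl functions

Let $N$ be even. Let $Q(\zeta)/Q(-\zeta)$, with $Q(0)=1$, be the diagonal Padé approximant of degree $N$ to $e^\zeta$. Put $E(z)=Q(-2iz)$. We use three classical facts; see [9, §§IV.3–IV.4] and [8, §10.49].

1. The zeros of $E$ lie in the open lower half-plane.
2. The remainder is
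$$e^\zeta Q(-\zeta)-Q(\zeta)=\frac{\zeta^{2N+1}}{(2N)!}\int_0^1\tau^N(1-\tau)^Ne^{\tau\zeta}d\tau .$$
3. For real $\xi$, $|E(\xi)|^2=1+\xi^2/(2N-1)+\cdots$ is a polynomial in $\xi^2$ with positive coefficients. Indeed, it is a constant multiple of $\xi^{2N+2}(\mathsf j_N(\xi)^2+\mathsf y_N(\xi)^2)$, where $\mathsf j_N,\mathsf y_N$ are the spherical Bessel functions.

Let $H_N$ be the diagonal Hamiltonian with Schur function $s_N(z)=-Q(2iz)/Q(-2iz)$. If $E=A-iB$ with $A,B$ real polynomials, its Weyl function is $B/A$. Lemma 9 applies, and $M_{22}(\ell)=1$.

**$H_N$ is far from the homogeneous string.** The rational function $g=(T_{21}+iT_{22})(\ell,\cdot)/E$ is bounded in $\mathbb C_+$. It satisfies $\operatorname{Im}g=|E|^{-2}$ on $\mathbb R$ and $g'(0)=M_{11}(\ell)-M_{22}(\ell)$. The Schwarz integral formula and fact 3 give
$$
M_{22}(\ell)-M_{11}(\ell)=\frac1\pi\int_{\mathbb R}\frac{1-|E(\xi)|^{-2}}{\xi^2}\,d\xi\ge\frac1{\sqrt{2N-1}} .
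$$
In particular $\ell\le2$, and
$$
d_2(H_N,I/2)\ge(8N)^{-1/2}.\tag{19}
$$

**A small correction makes the Weyl functions much closer.** Fix a small $\gamma>0$, and let $N$ be large in terms of $\gamma$. By facts 1 and 3, $|E|\ge1$ on $\mathbb C_+$. So fact 2 gives
$$
|s_N(z)+e^{2iz}|\le\frac{2|z|^{2N+1}}{(2N)!}\le(2\gamma)^{2N}\qquad(z\in\mathbb C_+,\ |z|\le\gamma N).
$$
Expand $s_N+e^{2iz}=\sum_k\beta_kw^k$, where $w=(z-i)/(z+i)$. The coefficients are real by symmetry. The circle $|w|=1-2/(\gamma N)$ lies in $|z|\le\gamma N$. So Cauchy's estimate gives $|\beta_k|\le(2\gamma)^{2N}e^{4N}$ for $k\le\gamma N^2$. The partial sum $\pi_N=\sum_{k\le\gamma N^2}\beta_kw^k$ therefore satisfies
$$|\pi_N|\le\eta:=(20\gamma)^{2N}\quad\text{on }\mathbb C_+.$$

Define
$$
s_1=\frac{s_N-\pi_N}{1+\eta},\qquad s_2=-\frac{e^{2iz}}{1+\eta}.
$$
These are the Schur functions of diagonal Hamiltonians $H_1,H_2$. Inserting an initial interval of length $2$ on which $H=I/2$ multiplies a Schur function by $e^{2iz}$. Hence $H_2=I/2$ on $[0,2]$.

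The difference $s_1-s_2$ is bounded by $2$ and vanishes to order greater than $\gamma N^2$ at $w=0$. Since $|w|\le1/3$ on $|z-i|\le1/2$,
$$
\delta(H_1,H_2)\le2\cdot3^{-\gamma N^2}.
$$

On the other hand, $|s_1-s_N|\le2\eta$ on $\mathbb C_+$. So the pair $H_1,H_N$ satisfies (B$_n$) with $\sqrt n=\log(1/\eta)$. By (15),
$$
d_2(H_1,H_N)\le C\Big(N\log\frac1{20\gamma}\Big)^{-1/2},
$$
with $C$ absolute. Choose $\gamma$ so small that this is at most half of the right side of (19). Then
$$
d_2(H_1,H_2)\ge cN^{-1/2},\qquad\delta(H_1,H_2)\le e^{-cN^2}.
$$
This is the diagonal lower bound of Theorem 1 for $X=2$. Scaling and (16) give every $X$. The proof of Theorem 1 is complete. ∎
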